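\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Stab}{Stab}
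\DeclareMathOperator{\Rist}{Rist}

\begin{document}

\title[Uniformity for integral specializations]{Uniformity for Integral Specializations of Iterated Galois Groups of PCF Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37P05; Secondary: 11G30, 11G50, 11S15}
\keywords{arboreal representation, Serre uniformity, Runge's method}

\begin{abstract}
For every post-critically finite (PCF) polynomial over a number field, we prove that one finite level of the preimage tree decides, for all integral base points at once, whether the specialized iterated Galois group equals the generic one. The result is unconditional and makes no assumption on the monodromy group. It follows from a dynamical analog of Serre's uniformity problem: only finitely many maximal subgroups of the generic group contain the group of an integral base point of bounded degree.
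\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation and setting}
The following notation is used in every section.
\begin{itemize}
\item $k$ is a number field, and $h$ is the absolute logarithmic Weil height;
\item absolute values on number fields extend the usual ones on $\QQ$;
\item $f\in k[x]$ is a PCF polynomial of degree $d\geq 2$;
\item $P=\{f^i(c): f'(c)=0,\ i\geq 1\}$, a finite set, and $U=\mathbb{A}^1\smallsetminus P$;
\item $K_n=k(f^{-n}(t))$ for a transcendental $t$, and $K_\infty=\bigcup_n K_n$;
\item $G_n=\Gal(K_n/k(t))$, and $G_\infty=\varprojlim G_n$;
\item $\St(n)$ is the kernel of $G_\infty\to G_n$;
\item $\Gamma=\Gal(\kbar K_\infty/\kbar(t))$ is the geometric subgroup of $G_\infty$;
\item $G_{\alpha,n}=\Gal(k(f^{-n}(\alpha))/k(\alpha))$ and $G_{\alpha,\infty}=\varprojlim G_{\alpha,n}$, for $\alpha\in U(\kbar)$.
\end{itemize}
We identify $G_{\alpha,\infty}$ with a decomposition group in $G_\infty$, which is determined up to conjugacy. We call $f$ \emph{special} if it is conjugate over $\kbar$ to $x^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

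\subsection{Overview of the problem}
A basic aim of the theory of arboreal representations is to compare $G_{\alpha,\infty}$ with $G_\infty$; see \cite{Jones}. Hilbert's irreducibility theorem handles any one level of the tree. To handle all of them, one would like a positive answer to the following question.

\begin{question}\label{q}
Is there an integer $m$, independent of $\alpha\in U(k)$, such that $G_{\alpha,m}=G_m$ implies $G_{\alpha,\infty}=G_\infty$?
\end{question}

Benedetto, Ghioca, Juul and Tucker \cite[Theorem~1.3]{BGJT} answered Question~\ref{q} for PCF rational functions whose geometric monodromy group is a $p$-group. Explicit levels are known for some quadratic maps \cite{ABCCF,EGKNU}. The proof in \cite{BGJT} rests on the fact that, under the $p$-group hypothesis, there are only finitely many maximal subgroups to avoid.

That finiteness is exceptional. It fails for iterated wreath products of alternating groups, which occur for the Belyi maps of \cite{BEK}. It was asked in \cite{BGJT} whether it holds for $x^d+c$ when $d$ is not a prime power, and Adams \cite{Adams} gave a negative answer. For certain Belyi maps, local conditions on $\alpha$ are known to force $G_{\alpha,\infty}=G_\infty$ \cite{BFHJY,BEK}, but these leave out many base points. Moreover, $G_{\alpha,\infty}$ can have infinite index for every $\alpha$ over a suitable Hilbertian field \cite{Gotshall}. So one expects the general case to require the arithmetic of number fields.

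Our first result removes the $p$-group hypothesis for polynomials and integral base points.

\begin{thm}\label{main1}
Let $f\in k[x]$ be any PCF polynomial. There is an integer $m=m(f,k)$ such that, for every algebraic integer $\alpha\in U(k)$,
\[ G_{\alpha,m}=G_m \quad\Longrightarrow\quad G_{\alpha,\infty}=G_\infty . \]
In particular, $G_{\alpha,\infty}=G_\infty$ for all algebraic integers $\alpha\in k$ outside a thin set.
\end{thm}

In fact every finite index is detected at a bounded level, and the bound is uniform over base points of bounded degree. For $I\geq1$, let $\cA_I$ be the set of $\alpha\in U(\kbar)$ with $[k(\alpha):k]\leq I$ for which $k(\alpha)$ has a finite place $v$ dividing $d$, and some place $w$, satisfying
\begin{equation}\label{AI}
|\alpha|_v\leq I \qquad\text{and}\qquad h(\alpha)\leq I\,(1+\log^+|\alpha|_w).
\end{equation}
The set $\cA_I$ contains every algebraic integer in $U(\kbar)$ of degree at most $I$ over $k$. For large $I$ it also contains all $S$-integers in $U(k)$, provided the finite set $S$ omits some prime dividing $d$.

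\begin{thm}\label{main2}
For every $I\geq 1$ there is an integer $m=m(f,k,I)$ such that, if $\alpha\in\cA_I$ and $[G_m:G_{\alpha,m}]\leq I$, then
\[ [G_\infty:G_{\alpha,\infty}]=[G_m:G_{\alpha,m}]. \]
\end{thm}

Both theorems come from the next one.

\begin{thm}\label{uniform}
For every $I\geq1$ there is $I'=I'(f,k,I)$ with the following property. Let $H\subseteq G_\infty$ be an open subgroup of index at most $I$, and let $M$ be a maximal open subgroup of $H$. If $G_{\alpha,\infty}\subseteq M$ for some $\alpha\in\cA_I$, then $[H:M]\leq I'$.
\end{thm}

Each maximal subgroup $M$ of $G_\infty$ defines a curve over the $t$-line, just as a maximal subgroup of $\mathrm{GL}_2(\ZZ/\ell\ZZ)$ defines a modular curve. Theorem~\ref{uniform} says that all but finitely many of these curves have \emph{no} integral points of degree at most $I$ over $U$. This is the analog, for integral points, of Serre's uniformity problem. Siegel's theorem does not give it, since that theorem allows finitely many points on each of infinitely many curves.

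We do not settle Question~\ref{q} for arbitrary $\alpha\in U(k)$ or for rational functions, and our $m$ is not explicit. Section~\ref{further} describes what remains.

\subsection{Our strategy of proof}
As in the work of Bilu and Parent \cite{BP} on split Cartan subgroups, we play an upper bound for $h(\alpha)$, coming from Runge's method, against a lower bound.

In Section~\ref{groups} we show that if $G_{\alpha,\infty}$ lies in a maximal subgroup of large index, then a positive proportion of the points $\beta\in f^{-n}(\alpha)$ lift to $k(\beta)$-points of a cover $Y\to U$. Here $n$ is large and $Y$ belongs to a finite list. Grouping the lifts by their ancestors $j$ levels down gives points on a cover $W_j\to U$ whose components have degree doubly exponential in $j$.

In Section~\ref{local} we estimate the different of $k(\beta)$ at a prime dividing $d$. The estimate confines our points to a very small part of $W_j$. In Section~\ref{heights} we take $d^j$ comparable to $n$ and apply the arithmetic Hodge index theorem twice. The confinement gives $1+h(\alpha)/d^n\geq e^{cn}$. On the other hand, the points of $W_j$ over $\infty$ have small fields of definition because $f$ is a polynomial, and Runge's method gives $h(\alpha)/d^n\leq n^{C}$. We assemble the proofs in Section~\ref{proofs}.

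Several of the tools have earlier sources. Commutator arguments of the kind in Section~\ref{groups} are standard for branch groups, and Peng \cite{Peng} has applied them, together with common quotients of pairs of sections, to PCF maps. Section~\ref{local} uses Fontaine's differentials \cite{Fo1} and ideas from \cite{Tate,Fo2}; for earlier results on wild ramification in preimage towers, see \cite{Feiner,HJ}. Varying a metric to detect a failure of equidistribution goes back to \cite{SUZ}, and the approach to Runge's method through height pairings goes back to Bombieri \cite{Bombieri}.

\section{Maximal subgroups}\label{groups}

Write $G=G_\infty$. This group acts faithfully on the tree of iterated preimages of $t$, and $\Gamma$ is transitive on each level. A vertex $y$ lies \emph{above} $x$ if $f^i(y)=x$ for some $i\geq0$. As a quotient of $\pi_1(U_{\kbar})$, the group $\Gamma$ is topologically finitely generated. The group $G$ has finitely many open subgroups of each index \cite[Theorem~2.5 and Lemma~3.10]{BGJT}. We identify finite $G$-sets with the corresponding finite \'etale covers of $U$.

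For each vertex $u$ of level $1$, fix a $\kbar$-automorphism of $\overline{k(t)}$ sending $t$ to $u$. Composing these identifies the tree above any vertex $x$ with the whole tree. We obtain surjective \emph{section maps}
\[ \phi_x\colon \Stab_G(x)\to G, \qquad\text{with } \phi_x(\Stab_\Gamma(x))=\Gamma. \]
If $x$ specializes to the preimage $\beta$ of $\alpha$, then $\phi_x$ maps the stabilizer of $x$ in $G_{\alpha,\infty}$ onto a conjugate of $G_{\beta,\infty}$.

Let $\Rist(x)$ be the group of elements of $\Gamma$ that fix every vertex not above $x$. For $x$ of level $n$, put $R_n=\phi_x(\Rist(x))$. This is a normal subgroup of $G$, it depends only on $n$, and $R_{n+1}\subseteq R_n$.

\begin{defin}
A finite $G$-set $Y$ is \emph{free} if, for every $n$, no point of $Y$ is fixed by all of $R_n$.
\end{defin}

Call two vertices of the same level \emph{separated} if they lie above different vertices of level $1$.

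\begin{lemma}\label{pairs}
Suppose $f$ is not special. There is a level $s$ such that, for all separated $x,y$ of level $s$, the image of $\Gamma\cap\St(s)$ under $(\phi_x,\phi_y)$ is open in $\Gamma\times\Gamma$.
\end{lemma}

\begin{proof}
We work over $\kbar$ and take $f$ monic and centered. Let $\psi(w)=w+\sum_{i\geq1}c_iw^{-i}$ be the series with $f(\psi(w))=\psi(w^d)$. Let $x,y$ be separated of level $n$. Put $F=\kbar(x,y)$, let $g$ be its genus, and let $\delta=[F:\kbar(x)]=[F:\kbar(y)]$. If we write $x=\psi(w)$, the conjugates of $y$ over $\kbar(x)$ have the form $\psi(\zeta w)$ with $\zeta^{d^n}=1\neq\zeta^{d^{n-1}}$. Each such $\zeta$ has order at least $2^n$.

We first show that $\delta\geq3$ for all separated pairs of large level. If $\delta\leq2$, write the conjugates as $\psi(\zeta w)$ and $\psi(\zeta'w)$, with $\zeta'=\zeta$ if $\delta=1$. Their sum and product are polynomials in $x$, so the sum is $(\zeta+\zeta')\psi(w)$.

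Suppose $\zeta'\neq-\zeta$ and $c_i\neq0$. Then $\zeta^{-i}+\zeta'^{-i}=\zeta+\zeta'\neq0$. Two complex numbers of modulus one are determined by their sum when it is nonzero. So $\{\zeta^{-i},\zeta'^{-i}\}=\{\zeta,\zeta'\}$, whence $\zeta^{i^2-1}=1$. If this case occurs for infinitely many $n$, then $\psi=w+c_1/w$, and $f$ is special.

Suppose $\zeta'=-\zeta$. Then $\psi$ is odd, and the product shows that $\psi(\zeta w)^2-\zeta^2\psi(w)^2$ is constant. If this case occurs for infinitely many $n$, then $\psi^2=w^2+c$, so $f^{\,}(x)^2-c=(x^2-c)^d$. If $c\neq0$, the coprime polynomials $f\pm\sqrt c$ would be $(x\pm\sqrt c)^d$ in some order, which is impossible for $d\geq2$. So $c=0$, and again $f$ is special.

Thus $\delta\geq3$ for all separated pairs at some level $n_0$. The normalization of the affine $x$-line in $F$ has $\delta$ punctures. Put $\chi=2g-2+\delta$, so that $\chi/\delta\geq1/3$ at level $n_0$. For $n\geq n_0$, the map $f^{n-n_0}\times f^{n-n_0}$ is a finite map from this affine curve onto one of level $n_0$. If the latter has invariants $\chi_0,\delta_0$, the map has degree $d^{n-n_0}\delta/\delta_0$. By Riemann--Hurwitz, $\chi/\delta\geq d^{n-n_0}/3$. We may therefore choose $s$ so that $g-1>\delta|P|$ for all separated pairs of level $s$.

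Let $F_x$ and $F_y$ be the fields generated over $\kbar$ by the vertices above $x$ and above $y$. By Goursat's lemma, it suffices to show that $F_xF\cap F_yF$ is finite over $F$. Let $Z$ be a subextension of finite degree $m$, and put $Z_x=Z\cap F_x$ and $Z_y=Z\cap F_y$. Since $F_x/\kbar(x)$ is Galois, $Z=Z_xF$. Likewise $Z=Z_yF$. Hence $Z=Z_xZ_y$, and both $[Z:Z_x]$ and $[Z:Z_y]$ are at most $\delta$. As $Z_x/\kbar(x)$ is unramified outside $P\cup\{\infty\}$, we have $[Z:Z_x]\,g(Z_x)\leq m\delta|P|/2$, and the same holds for $y$. Castelnuovo's inequality \cite[Theorem~3.11.3]{Stich} now gives
\begin{align*}
m(g-1)<g(Z)&\leq [Z:Z_x]\,g(Z_x)+[Z:Z_y]\,g(Z_y)+(\delta-1)^2\\
&\leq m\delta|P|+\delta^2 .
\end{align*}
Thus $m\leq\delta^2$.
\end{proof}

Fix $I\geq1$. Suppose first that $f$ is not special. Let $N$ be the intersection of $\Gamma\cap\St(s)$ with all open subgroups of $G$ of index at most $I$. For $x$ of level $s$, put $A_x=N\cap\ker\phi_x$. These are normal subgroups of $N$, they are permuted by $G$, and their intersection is trivial. By Lemma~\ref{pairs}, the group
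\[ O=\bigcap_{x,y\text{ separated}}A_xA_y \]
is open in $\Gamma$, and it is normal in $G$. If $f$ is special, then $\Gamma$ is virtually procyclic. In that case let $O$ be an abelian open subgroup of $\Gamma$ that is normal in $G$ and lies in every open subgroup of index at most $I$.

In both cases let $O_1$ be the intersection of the maximal open normal subgroups of $O$. It is open in $O$, because $O$ is finitely generated and its simple quotients have order at most $d!$. Put $I_1=\max\{I,[\Gamma:O_1]\}$.

\begin{lemma}\label{descend}
Let $H\subseteq G$ be open of index at most $I$, and let $\Sigma$ be a finite primitive $H$-set with $|\Sigma|>I_1$. Let $J\subseteq\Gamma$ be a closed normal subgroup of $H$ that is transitive on $\Sigma$. Then $f$ is not special. Moreover, there is a vertex $u$ of level $1$ such that $B=H\cap\ker\phi_u$ is not transitive on $\Sigma$, while $J\cap\Rist(u)$ is transitive on the set of $B$-orbits.
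\end{lemma}

\begin{proof}
Let $Q$ be the image of $H$ in $\mathrm{Sym}(\Sigma)$, and denote images of subgroups by a tilde. Since $|\Sigma|>[\Gamma:O_1]$, we have $\wt O_1\neq1$. So $\wt O$ is not a direct product of simple groups. An abelian normal subgroup of a primitive group is elementary abelian, so $f$ is not special.

Say that a group is \emph{inner on} a subgroup $W$ if it acts on $W$ by inner automorphisms of $W$. Let $V\subseteq\wt J$ be a minimal normal subgroup of $Q$. Then $VC_Q(V)$ is the socle of $Q$ \cite[Theorem~4.3B]{DM}, and its normal subgroups are direct products of simple groups. Hence $\wt O$ is not inner on $V$. In particular $V=[V,\wt N]$, so $V$ lies in the image of $J\cap N$.

The group $V$ is the product of the $Q$-conjugates of a minimal normal subgroup $W$ of $\wt N$. If $\wt A_x$ and $\wt A_y$ were both inner on $W$ for separated $x,y$, then $\wt O$ would be inner on every conjugate of $W$, and hence on $V$. So there is a vertex $u$ of level $1$ with the following property: if $y_1,\dots,y_r$ are the vertices of level $s$ not above $u$, then no $\wt A_{y_i}$ is inner on $W$. It follows that
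\[ W=[W,\wt A_{y_1},\dots,\wt A_{y_r}], \]
with left-normed commutators. Hence $W$ lies in the image of $J\cap\bigcap_iA_{y_i}\subseteq J\cap\Rist(u)$. Each conjugate of $W$ then lies in the image of $J\cap\Rist(u')$ for some $u'$ of level $1$, and this group lies in $B$ if $u'\neq u$. As $V$ is transitive, $J\cap\Rist(u)$ is transitive on the $B$-orbits.

It remains to show that $B$ is not transitive. Since $[B,N]\subseteq B\cap N$ and $\bigcap_xA_x=1$, we have
\begin{equation}\label{comm}
[B,N,A_{y_1},\dots,A_{y_r}]=1 .
\end{equation}
Put $V_1=V\cap\wt B$. By \eqref{comm}, every minimal normal subgroup of $\wt N$ inside $V_1$ is centralized by some $\wt A_{y_i}$. In particular $W\cap V_1=1$.

Suppose $B$ is transitive. It commutes with $\Rist(u)$, so $W$ is semiregular. Fix $\omega\in\Sigma$. Then $\wt N=V\wt N_\omega$. The group $L_i=\wt N_\omega\cap V\wt A_{y_i}$ is normal in $\wt N_\omega$ and satisfies $VL_i=V\wt A_{y_i}$. Thus $L_i$ is not inner on $W$, and $[W,L_i]=W$.

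Let $B_1=\{b\in\wt B:b\omega\in W\omega\}$. The rule $b\omega=w^{-1}\omega$ defines an $\wt N_\omega$-equivariant surjective homomorphism $B_1\to W$. So $[B_1,\wt N_\omega,L_1,\dots,L_r]$ also maps onto $W$. By \eqref{comm} this group lies in $V$, and hence in $V_1$. Therefore
\[ W\subseteq V_1V_\omega . \]

Since $W\cap V_1=1$, we get $V_\omega\neq1$, so $V$ is a product of nonabelian simple groups. The group $V_\omega$ projects onto each simple factor of $W$. It then projects onto every simple factor of $V$, because $Q_\omega$ permutes these transitively. By Scott's lemma \cite[p.~328]{Scott}, $V_\omega$ is a direct product of full diagonal subgroups supported on disjoint sets of factors.

Let $S$ be a simple factor of $W$, and let $D$ be the diagonal subgroup involving $S$. Since $S\subseteq V_1V_\omega$, all other factors involved in $D$ lie in $V_1$. Since $S$ is semiregular, there is at least one such factor $S'$. Some $\wt A_{y_i}$ centralizes $S'$, so $L_i$ is inner on $S'$. As $L_i$ normalizes $V_\omega$ and $V_1$, it normalizes $D$ and $S$. Through the isomorphisms $S\cong D\cong S'$, it is inner on $S$. Finally, $L_i$ is normal in $\wt N_\omega$, which permutes the factors of $W$ transitively. So $L_i$ is inner on $W$, a contradiction.
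\end{proof}

We say that $\beta\in U(\kbar)$ \emph{lifts} to a cover $Y\to U$ if it is the image of a point of $Y(k(\beta))$.

\begin{prop}\label{reduce}
Let $H\subseteq G$ be open of index at most $I$. Let $M$ be a maximal open subgroup of $H$ with $H\cap\Gamma\not\subseteq M$ and $[H:M]>I_1$. Then $f$ is not special, and there are an integer $n$ and a transitive $G$-set $Y$ such that
\begin{enumerate}
\item $[H:M]\leq I_1^{d^n}$ and $|Y|\leq II_1$;
\item $R_n$ fixes no point of $Y$;
\item if $G_{\alpha,\infty}\subseteq M$, then at least $d^n/I$ points of $f^{-n}(\alpha)$ lift to $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{descend} with $\Sigma=H/M$ and $J=H\cap\Gamma$. The group $H_u=\phi_u(\Stab_H(u))$ has index at most $I$ in $G$ and acts transitively on the $B$-orbits. Let $\Sigma_u$ be a primitive quotient of this action, with $|\Sigma_u|\geq2$. The group $J_u=\phi_u(J\cap\Rist(u))\subseteq\Gamma$ is normal in $H_u$ and transitive on $\Sigma_u$. The partition of $\Sigma$ into the fibers of $\Sigma\to\Sigma_u$ has at most $d$ translates under $H$. By primitivity their common refinement consists of points, so $|\Sigma|\leq|\Sigma_u|^d$.

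If $|\Sigma_u|>I_1$, repeat with $(H_u,\Sigma_u,J_u)$, and so on. After $n$ steps we have a vertex $x$ of level $n$, a primitive set $\Sigma_x$ for $H_x=\phi_x(\Stab_H(x))$, and a $\Stab_H(x)$-equivariant surjection $\Sigma\to\Sigma_x$. The group $H\cap\Rist(x)$ is transitive on $\Sigma_x$, and $|\Sigma|\leq|\Sigma_x|^{d^n}$. Since $\Rist(x)\subseteq\St(n)$ acts trivially on $\Sigma$ for large $n$, the process stops, with $2\leq|\Sigma_x|\leq I_1$.

Let $M'\subseteq H_x$ be the stabilizer of a point of $\Sigma_x$, and put $Y=G/M'$. Then (1) holds. The normal subgroup $R_n$ is not contained in $M'$, which gives (2). If $G_{\alpha,\infty}$ fixes a point of $\Sigma$, then for each $x'$ in the orbit $Hx$, the section of its stabilizer at $x'$ is conjugate into $M'$. As $|Hx|\geq d^n/I$, we get (3).
\end{proof}

\section{Ramification at a prime dividing the degree}\label{local}

In this section $f$ is not special, $p$ is a prime dividing $d$, and $E$ is a finite extension of $\QQ_p$ containing $k$. Let $\DD$ be the closed unit disc of $\Ebar$, and write $\overline\cO$ for the same set viewed as a ring. After scaling the variable by a power of $p$, we may assume that
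\begin{equation}\label{scale}
P\subseteq\DD\qquad\text{and}\qquad f^{-1}(\DD)\subseteq p\DD .
\end{equation}
Let $C_0>1$ be the largest absolute value of a coefficient of $f$.

\subsection{Random preimages}
Given $\beta_0\in\DD$, choose each $\beta_i$ at random among the $d$ roots of $f(x)=\beta_{i-1}$, counted with multiplicity. For $l\leq i$, put $\Pi_{l,i}=|(f^{i-l})'(\beta_i)|$.

\begin{lemma}\label{random}
There is $\theta<1$ such that the following hold for all $\beta_0\in\DD$ and all $j\geq0$.
\begin{enumerate}
\item[(a)] $\Pr(\Pi_{0,j}>\theta^j)\leq C\theta^j$, where $C$ depends only on $f$.
\item[(b)] For nonzero $\Delta\in\Ebar[x]$ and $\varepsilon>0$, we have $\Pr(|\Delta(\beta_j)|<\varepsilon)\leq C(\theta^j+\varepsilon^c)$, where $C,c>0$ depend only on $f$ and $\Delta$.
\end{enumerate}
Moreover, the Berkovich Julia set of $f$ contains a point of type~II.
\end{lemma}

\begin{proof}
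In a coordinate in which $f$ is monic, we have
\[ \prod_{f^i(x)=t}f'(x)=\pm d^{d^i}\prod_{f'(b)=0}(f^i(b)-t),\qquad
\prod_{f^i(x)=x}f'(x)=\pm d^{d^i}\prod_{f'(b)=0}(f^i(b)-b). \]
The first identity shows that $\log|f'(\beta_i)|$ has expectation at most $\log|d|+O(d^{-i})$. Since $|d|<1$, there is $j_1$ such that $\log\Pi_{0,j_1}$ has expectation at most $-1$ for every $\beta_0$. This variable is bounded above, and it takes each of its values with probability at least $d^{-j_1}$. So for a large constant $T$, the bounded variable $\max\{\log\Pi_{0,j_1},-T\}$ also has expectation at most $-1$. Azuma's inequality, applied to blocks of $j_1$ steps, gives (a).

Since $f$ is not conjugate to $x^d$, the centered form of $f^2$ has a nonzero coefficient other than the leading and constant ones. So there is $\varepsilon_0>0$ such that no fiber of $f^2$ lies in a disc of radius $\varepsilon_0$. For $i\leq j$, the event that $\beta_j$ lies in a given disc of radius $\varepsilon_0C_0^{-i}$ forces each of $\beta_{j-i},\dots,\beta_j$ into a prescribed disc of radius $\varepsilon_0$. It therefore has probability at most $(1-d^{-2})^{\lfloor i/2\rfloor}$. Applying this to discs about the roots of $\Delta$ gives (b).

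For large $i$, the second identity shows that a product of multipliers has absolute value less than $1$. So some iterate $g$ of $f$ has a finite attracting fixed point. The largest closed disc about this point that $g$ maps into itself has radius in $p^{\QQ}$, and $g$ maps it onto itself with degree at least $2$. Its boundary point is a repelling fixed point of type~II, which lies in the Julia set.
\end{proof}

\subsection{The different}
By \cite[Th\'eor\`eme~1]{Fo1}, the module $\Omega=\Omega_{\overline\cO/\cO_E}$ is isomorphic to $\Ebar/\overline\cO$. Fix an isomorphism. For $x\in\DD$, let $\dot x\in\Ebar$ represent $\dd x$, and put $\|x\|=\max\{1,|\dot x|\}$. If $x\in\cO_L$ for a finite extension $L/E$ with different $\fd_{L/E}$, then $\|x\|\leq|\fd_{L/E}|^{-1}$. Also $\|\xi\|\to\infty$ as $\xi$ runs over roots of unity of growing $p$-power order. Clearing denominators in $f$ and differentiating gives
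\begin{equation}\label{chain}
\max\{C_0,\|f(x)\|\}=\max\{C_0,|f'(x)|\,\|x\|\}\qquad\text{for }x\in f^{-1}(\DD).
\end{equation}

\begin{lemma}\label{trigger}
For every $B\geq1$ there is $j$ such that every point of $\DD$ has an iterated preimage $x$, of depth at most $j$, with $\|x\|>B$.
\end{lemma}

\begin{proof}
Suppose not. Choose $t_j\in\DD$ such that $\|x\|\leq B$ for all its preimages $x$ of depth at most $j$. Let $\zeta$ be a Julia point of type~II. The forward images of any neighborhood of $\zeta$ cover the Berkovich affine line \cite[Theorem~10.56]{BR}, and finitely many of them cover the compact unit disc. Replacing the $t_j$ by suitable preimages and passing to a subsequence, we may assume that $t_j\to\zeta$.

Let $\KK$ be a nonprincipal ultrapower of $\Ebar$, with the limit function $|\cdot|\colon\KK\to[0,\infty]$, and put $t=(t_j)\in\KK$. Let $\cF$ be the algebraic closure of $\Ebar(t)$ in $\KK$. On $\cF$, the function $|\cdot|$ is an absolute value. On $\Ebar(t)$ it is the Gauss norm for some affine coordinate $T$.

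Put $B'=p^2B$ and $\mathfrak b=\{a\in\KK:|a|\leq B'\}$. If $a=(a_j)$ lies in the valuation ring $\cO_\cF$, then $pa_j\in\DD$ for almost all $j$. Sending $a$ to $p^{-1}$ times the sequence of representatives of $\dd(pa_j)$ defines an $\cO_E$-linear derivation
\[ \partial\colon\cO_\cF\to\KK/\mathfrak b. \]
It satisfies $\partial c\equiv\dot c$ for $c\in\overline\cO$, and it kills every iterated preimage of $t$.

Let $q$ be a power of $p$, and choose $z\in\cF$ with $z^q=T$. By Lemma~\ref{random}(a), there are preimages $x\in f^{-i}(t)$ with $|(f^i)'(x)|$ arbitrarily small. For a suitable such $x$ we have $\dd z=a\,\dd x$ in $\Omega_{\cF/\Ebar}$ with $a\in\cO_\cF$. Because $\Ebar$ is algebraically closed, $\Omega_{\cO_\cF/\overline\cO}$ is torsion-free \cite[Theorem~6.5.20]{GR}, so the same equality holds in that module. Hence in $\Omega_{\cO_\cF/\cO_E}$ we have
\[ \dd z=a\,\dd x+\sum_l w_l\,\dd c_l,\qquad w_l\in\cO_\cF,\quad c_l\in\overline\cO . \]
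Put $u=z^{-1}\sum_lw_l\dot c_l\in\cF$. Let $\sigma$ be an isometric automorphism of $\cF/\Ebar(t)$, and write $\sigma z=\xi z$. Applying $\sigma$ and then $\partial$ to the last display gives $\partial(\sigma z)\equiv\sigma(zu)$. Comparing with the case $\sigma=1$, we get
\begin{equation}\label{cocycle}
|\sigma u-u-\dot\xi/\xi|\leq B' .
\end{equation}

Let $\cF_0$ be the fixed field of all such $\sigma$. It is the henselization of $\Ebar(t)$. By \eqref{cocycle}, all conjugates of $u$ over $\cF_0(z)$ lie within $B'$ of $u$. Ax's theorem \cite{Ax} then gives $u_1\in\cF_0(z)$ with $|u-u_1|\leq p^2B'$. The residues of $1,z,\dots,z^{q-1}$ are linearly independent over the residue field of $\cF_0$. So these elements form an orthonormal basis of $\cF_0(z)$, and we may choose $\sigma$ with $\xi$ of order $q$. The constant coefficient of $\sigma u_1-u_1$ is zero, so \eqref{cocycle} gives $\|\xi\|\leq p^2B'$. This is false for large $q$.
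\end{proof}

\begin{prop}\label{different}
For every $\varepsilon>0$ there is $B$ such that, for all large $n$ and all $\beta_0\in E\cap\DD$, with probability at least $1-\varepsilon$ we have
\[ \|\beta_n\|\geq\theta^{-n}/B\qquad\text{and}\qquad|\fd_{E(\beta_n)/E}|^{-1}\leq B\|\beta_n\| . \]
\end{prop}

\begin{proof}
We will discard five events, each of probability at most $\varepsilon/5$. By Lemma~\ref{random}(a) there is $B_1$ such that, from any starting point, $\Pi_{0,j}\leq B_1$ for all $j$ outside one such event. By Lemma~\ref{trigger}, applied repeatedly, there is $l$ such that outside another, $\|\beta_i\|>C_0B_1$ for some $i\leq l$. Start from the first such $i$. Induction using \eqref{chain} gives $\|\beta_{i+j}\|=\|\beta_i\|/\Pi_{i,i+j}>C_0$ for all $j$. In particular
\begin{equation}\label{lowernorm}
\|\beta_n\|\geq 1/\Pi_{l,n}\qquad\text{for } n\geq l.
\end{equation}
We may enlarge $l$. By Lemma~\ref{random} and a union bound, if $l$ and then $B_2$ are large, then outside three more events we have, for all $l\leq i\leq n$,
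\begin{equation}\label{three}
\Pi_{l,i}\leq B_2\theta^{i-l},\qquad \Pi_{i,n}\leq B_2\theta^{n-i},\qquad |f'(\beta_i)|\geq\theta^{n-i}/B_2 .
\end{equation}
The first assertion follows from \eqref{lowernorm} and \eqref{three}.

Put $E_1=E(\beta_l)$, $L=E(\beta_n)$ and $\fd=\fd_{L/E_1}$. Since $[E_1:E]\leq d^l$, the different of $E_1/E$ is bounded. So it suffices to bound $|\fd|^{-1}$, and we may assume $L\neq E_1$. Write $\cO_L=\cO_{E_1}[\varpi]$, and let $\Phi$ be the minimal polynomial of $\varpi$. Let $\varpi'\ne\varpi$ be a root of $\Phi$ nearest to $\varpi$, and let $\mathcal B$ be the smallest closed disc containing both. Then $|\Phi|\leq|\Phi'(\varpi)|=|\fd|$ on $\mathcal B$.

For $l\leq i\leq n$, write $\beta_i=g_i(\varpi)$ with $g_i\in\cO_{E_1}[X]$ and $g_l$ constant. Let $r_i$ be the radius of the disc $g_i(\mathcal B)$, so $r_l=0$. The polynomial $f(g_i)-g_{i-1}$ is divisible by $\Phi$, and its coefficients have absolute value at most $C_0$. Hence
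\[ |f'(\beta_i)|\,r_i\leq\max\{r_{i-1},C_0|\fd|\}. \]
By induction, $r_i\leq C_0|\fd|/\Pi_{i',i}$ for some $i'$ with $l\leq i'<i$.

Now take the least $i$ with $g_i(\varpi')\neq\beta_i$, which exists because $\beta_n$ generates $L$. Then $g_i(\varpi')$ and $\beta_i$ are distinct points of $\DD$ with the same image under $f$, so $|f'(\beta_i)|\leq C_0r_i$. Using \eqref{three},
\[ C_0^2|\fd|\geq|f'(\beta_i)|\,\Pi_{i',i}=\frac{|f'(\beta_i)|\,\Pi_{l,n}}{\Pi_{l,i'}\,\Pi_{i,n}}\geq\frac{\Pi_{l,n}}{B_2^3}. \]
Together with \eqref{lowernorm}, this proves the second assertion.
\end{proof}

\subsection{A constraint on lifts}\label{sec:W}
Let $Y\to U$ be a finite \'etale cover over $k$. Put $Y^+=Y\sqcup U$, and let $\nu$ be the degree of $Y^+\to U$. Let $W_j\to U$ be the Weil restriction of $Y^+$ along $f^j$. Thus a point of $W_j$ over $t$ is a family $\eta=(\eta_x)_{x\in f^{-j}(t)}$ with $\eta_x\in Y^+$ over $x$, and $W_j$ has degree $\nu^{d^j}$ over $U$. We call $x$ \emph{active} in $\eta$ if $\eta_x\in Y$.

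Choose a function $y$ on $Y$, integral over $k[x]$, such that both $y$ and $y'=\dd y/\dd x$ separate the points of the generic fiber. A primitive integral element times a suitable power of $x$ will do. Scale $y$ so that $|y|\leq1$ over $\DD$, and extend it by zero to $Y^+$. The reciprocals of the differences of the branches of $y'$ are algebraic functions. So there is a nonzero $\Delta\in k[x]$ such that
\begin{equation}\label{Delta}
|y'(\eta_1)-y'(\eta_2)|\geq|\Delta(x)|
\end{equation}
for all distinct $\eta_1,\eta_2\in Y$ over the same $x\in\DD\cap U$. On $W_{j_0}$, define
\[ \Psi(\eta)=\sum_x y(\eta_x),\qquad \Psi'(\eta)=\frac{\dd\Psi}{\dd t}(\eta)=\sum_x\frac{y'(\eta_x)}{(f^{j_0})'(x)} . \]
For large $j_0$ the denominators are usually small, so one expects $\Psi'$ to be large. At the points that concern us, it is not.

\begin{lemma}\label{constraint}
For every $\varepsilon>0$ there is $B\in p^{\ZZ}$, $B\geq1$, such that the following holds for every $j_0$, all $n$ large in terms of $j_0$, and all $\alpha\in U(E)\cap\DD$. For all but at most $\varepsilon d^n$ points $z\in f^{-n}(\alpha)$, every $\eta\in W_{j_0}(E(z))$ over $z$ satisfies $|\Psi'(\eta)|\leq B$.
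\end{lemma}

\begin{proof}
Take $B$ from Proposition~\ref{different} for $\varepsilon/2$. There is $F\in\cO_E[t,X]$, monic and separable in $X$, with $F(t,\Psi)=0$ on $W_{j_0}$. Let $\Delta_F(t)$ be its discriminant. By Lemma~\ref{random}(b), for large $n$ all but $\varepsilon d^n$ points $z$ satisfy both the conclusion of Proposition~\ref{different} and $|\Delta_F(z)|\geq B\theta^n$.

For such $z$, evaluate the partial derivatives of $F$ at $(z,\Psi(\eta))$. Then $|F_X|\geq|\Delta_F(z)|\geq1/\|z\|$. Since $\Psi(\eta)\in\cO_{E(z)}$, we have $\|\Psi(\eta)\|\leq B\|z\|$. The relation $F_t\,\dd z+F_X\,\dd(\Psi(\eta))=0$ in $\Omega$ gives
\[ |F_t|\,\|z\|\leq\max\{1,B|F_X|\,\|z\|\}=B|F_X|\,\|z\| . \]
Hence $|\Psi'(\eta)|=|F_t/F_X|\leq B$.
\end{proof}

\section{Two height bounds}\label{heights}

This section proves the following uniform form of Hilbert irreducibility in backward orbits.

\begin{thm}\label{hilbert}
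Suppose $f$ is not special. Let $Y$ be a free $G_\infty$-set, let $\rho\in(0,1)$ be rational, and let $I\geq1$. For all large $n$ and all $\alpha\in\cA_I$, fewer than $\rho d^n$ points of $f^{-n}(\alpha)$ lift to $Y$.
\end{thm}

Assume the contrary, so that there are counterexamples $(\alpha,n)$ with $n$ arbitrarily large. We may enlarge $k$ by a fixed finite extension. Passing to a subsequence, we may assume that the place $v$ in \eqref{AI} lies over a fixed prime $p$ and induces a fixed embedding of $k$ in $\overline{\QQ}_p$. The completions $k(\alpha)_v$ have bounded degree, so they lie in one finite extension $E$ of $\QQ_p$. After scaling the variable by a power of $p$ and enlarging $I$, we may assume that \eqref{scale} holds and that $\alpha\in\DD$.

From now on, $c,C>0$ and all implied constants are independent of $(\alpha,n)$, and $n$ is large. Put
\[ \fh=1+h(\alpha)/d^n . \]

\subsection{Preliminary results}
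For each $\beta\in f^{-n}(\alpha)$ that lifts to $Y$, choose a lift, equivariantly under $\Gal(\kbar/k(\alpha))$. Send every other $\beta$ to the extra sheet of $Y^+$. For $j\leq n$, each $\gamma\in f^{-(n-j)}(\alpha)$ then acquires a lift $\tilde\gamma\in W_j(k(\gamma))$. We will use two values of $j$, both with $d^j\asymp n$. In particular $h(\gamma)\leq n^{O(1)}\fh$, by comparison with the canonical height.

Let $A$ be the set of those $\tilde\gamma$ with at least $\rho d^j/2$ active coordinates. It is stable under $\Gal(\kbar/k(\alpha))$, and
\[ \rho d^{n-j}/2\leq|A|\leq d^{n-j}. \]
Let $X$ run over the smooth completions of the geometric components of $W_j$ that meet $A$. Put $A_X=A\cap X$ and $D_X=|A_X|$, and let $M_X$ be the degree of $t\colon X\to\PP^1$.

The number of active coordinates is constant on $X$. The groups $\Rist(x)$ act on separate coordinates of $W_j$, each through $R_j$. Since $Y$ is free, each fiber of $X$ over $U$ is therefore a disjoint union of \emph{boxes} $\prod_x\mathcal B_x$, with $|\mathcal B_x|\geq2$ for every active $x$. Hence
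\begin{equation}\label{MX}
M_X\geq2^{\rho d^j/2}\qquad\text{and}\qquad\sum_XM_X\leq\nu^{d^j}.
\end{equation}

We work over a number field $K\supseteq k(\alpha)$ over which all the curves $X$, the points of $A$, and the points over $\infty$ are defined. For a place $u$ of $K$, put $n_u=[K_u:\QQ_u]/[K:\QQ]$. The places over a given place of $k(\alpha)$ have total weight at least $c$.

We use the normalized intersection pairing of integrable adelic divisors $\hat D=(D,(g_u))$ on $X$; see \cite{Zhang,Moriwaki}. It is symmetric and bilinear, and it vanishes on the principal divisors $(\operatorname{div}\varphi,-\log|\varphi|)$. If $D$ and $D'$ have disjoint supports, then
\begin{equation}\label{pairing}
\hat D\cdot\hat D'=\sum_un_u\Big(g'_u(D)+\int g_u\,c_1(\hat D')_u\Big).
\end{equation}
The Hodge index theorem of Faltings and Hriljac states that $\hat D^2\leq0$ when $\deg D=0$; for adelic divisors, see \cite[\S2.3]{YZ} or \cite[\S7.1]{Moriwaki}. Let $\hat L=(t^*\infty,\log^+|t|)$, so that $\hat L^2=0$ and $\deg L=M_X$. Applying the theorem to $\hat D-(\deg D/M_X)\hat L$ shows that the form
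\[ \langle\hat D,\hat D'\rangle=-\hat D\cdot\hat D'+\frac{\deg D}{M_X}\,\hat D'\cdot\hat L+\frac{\deg D'}{M_X}\,\hat D\cdot\hat L \]
is positive semidefinite.

We also use the quantitative form of Eisenstein's theorem \cite[\S6]{BB}. Suppose a Puiseux series in $z$ satisfies a polynomial equation of degree at most $\delta$ and height at most $h_0$ over a number field. Then there are radii $r_u\leq1$, indexed by the places of that field and almost all equal to $1$, such that the series converges for $0<|z|_u<r_u$ and $\sum_un_u\log(1/r_u)\leq\delta^{O(1)}(1+h_0)$.

The coordinates $x$ and $y(\eta_x)$ on $W_j$ satisfy equations over $k[t]$ of degree and height $n^{O(1)}$, namely $f^j(x)=t$ and a resultant. So for each $a=\tilde\gamma\in A$ there are radii $r_{a,u}\leq1$, almost all equal to $1$, with
\begin{equation}\label{radii}
\sum_un_u\log(1/r_{a,u})\leq n^{O(1)}\fh ,
\end{equation}
such that the branch of $X$ through $a$ maps isomorphically onto the disc $|t-\gamma|_u<r_{a,u}$. We may shrink finitely many radii slightly, so that they lie in the value groups and the branch extends over the closed disc at archimedean places.

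Let $g_{a,u}$ be $\log(r_{a,u}/|t-\gamma|_u)$ on this branch and $0$ elsewhere. This defines an adelic divisor $\hat a$ with nonnegative Green functions. Its curvature at $u$ is a probability measure on the boundary of the branch. By \eqref{pairing},
\[ \hat a\cdot\hat a'\geq0\quad(a\neq a'),\qquad 0\leq\hat a\cdot\hat L\leq h(\gamma)+\log2,\qquad\hat a^2=\sum_un_u\log r_{a,u}. \]
For the last formula, subtract the principal divisor of $t-\gamma$ from one factor. With $\hat A_X=\sum_{a\in A_X}\hat a$, we obtain
\begin{equation}\label{AA}
\langle\hat A_X,\hat A_X\rangle\leq n^{O(1)}\,\fh\,\big(D_X+D_X^2/M_X\big).
\end{equation}

\subsection{The lower bound}

\begin{prop}\label{lower}
We have $\fh\geq e^{cn}$.
\end{prop}

\begin{proof}
Take $B$ from Lemma~\ref{constraint} with $\varepsilon=\rho^2/64$. Call a point $x$ \emph{good} if
\[ |\Delta(x)|\geq pB\,|(f^{j_0})'(x)| . \]
By Lemma~\ref{random}, we can fix $j_0$ such that, for every $z\in\DD$, at most a proportion $\rho/4$ of the points of $f^{-j_0}(z)$ fail to be good. Let $j$ be the largest integer with $\nu^{d^j}\leq d^{n/2}$, and put $N=d^{j-j_0}$. Then $N\asymp n$.

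A point $\eta\in W_j$ over $t$ restricts to a point of $W_{j_0}$ over each of the $N$ points $z\in f^{-(j-j_0)}(t)$. Let $\Psi_z$ and $\Psi'_z$ be the values of $\Psi$ and $\Psi'$ there. At a place $u\mid v$ of $K$, put
\[ \lambda_z=\log_p^+\frac{|\Psi_z'|}{B}-\log_p^+\frac{|\Psi'_z|}{pB}\in[0,1],\qquad
\Lambda=\max\Big\{0,\ \frac{\rho N}{16}-\sum_z\lambda_z-N\log_p^+(p|t|)\Big\}. \]
Here $\log_p$ is the real logarithm to base $p$. The function $\Lambda$ is symmetric in the points $z$, so it is a continuous piecewise linear function on the Berkovich space of $X$. It takes values in $[0,N]$ and vanishes where $|t|\geq1$. Let $\hat\Lambda$ be the adelic divisor with underlying divisor $0$, Green function $\Lambda$ at each $u\mid v$, and Green function $0$ elsewhere. Then $\hat\Lambda\cdot\hat L=0$.

\emph{Step 1: $\Lambda$ is large on $A$.}
Each point $\tilde\gamma\in A$ restricts to points $\tilde z\in W_{j_0}(k(z))$ with $z\in f^{-(n-j_0)}(\alpha)$. By Lemma~\ref{constraint}, $\lambda_z=0$ for all but $\varepsilon d^{n-j_0}$ of these. Also $|\gamma|\leq1/p$ by \eqref{scale}. So at each $u\mid v$,
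\[ \sum_{a\in A}\Lambda(a)\geq\frac{\rho N}{16}|A|-\varepsilon d^{n-j_0}\geq\frac{\rho^2}{64}\,d^{n-j_0}. \]
On the branch through $a$, of radius $r=r_{a,u}$, the functions $z$ and $\Psi_z$ are bounded by $1$. So $\Psi'_z=(f^{j-j_0})'(z)\,\dd\Psi_z/\dd t$ is bounded there by $C_0^j/r$. It follows that $\Psi_z'$ varies by less than $1$ on the closed subdisc of radius $r^2/(pC_0^j)$, and that $\Lambda$ is constant on this subdisc. Replace $r_{a,u}$ by this smaller radius for all $u\mid v$. This preserves \eqref{radii} and \eqref{AA}, and \eqref{pairing} now gives
\begin{equation}\label{big}
\sum_X\hat A_X\cdot\hat\Lambda\geq c\,d^{n-j}.
\end{equation}

\emph{Step 2: $\Lambda$ vanishes on most of each fiber.}
Let $t\in\DD\cap U$, and choose $\eta$ uniformly in one of the boxes that make up the fiber of $X$ over $t$. At least $\rho d^j/4$ of the coordinates $x$ are both active and good. So at least $\rho N/4$ of the points $z$ have such a coordinate above them. By \eqref{Delta}, changing that coordinate alone changes $\Psi'_z$ by a quantity of absolute value at least $pB$. Given the other coordinates, at most one of its values can therefore give $|\Psi_z'|<pB$. Thus $\lambda_z=1$ with probability at least $1/2$. The $\lambda_z$ are independent, so Hoeffding's inequality gives $\Pr(\Lambda>0)\leq e^{-cN}$.

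Let $\wt X\to X$ be a geometrically connected Galois cover of the $t$-line, with group $\cG$, on which all the coordinates are defined. We conclude that for every Berkovich point $\xi$ of $\wt X$,
\begin{equation}\label{rare}
\#\{\sigma\in\cG:\Lambda(\sigma\xi)>0\}\leq e^{-cN}|\cG| .
\end{equation}
Indeed, the set where this fails is open, and it contains no classical point over $U$.

\emph{Step 3: the energy of $\Lambda$.}
For $R>0$, let $\delta_R$ be the Dirac mass at the boundary point of the disc of radius $R$ about $0$. Let $\mu$ be the sum of $Nt^*\delta_{1/p}$ and the measures $\varphi^*\delta_B$, where $\varphi$ runs over the nonconstant $\cG$-conjugates of the functions $\Psi'_z$. There are at most $N\nu^{d^{j_0}}$ such conjugates. Each is a pullback of $\Psi'$ from $W_{j_0}$, so it has degree $O(|\cG|)$. Thus $\mu$ is a $\cG$-invariant positive measure of mass $O(N|\cG|)$.

Both functions in the maximum defining $\Lambda$ have Laplacian at least $-C\mu$, so $dd^c\Lambda\geq-C\mu$. By \eqref{rare} and the invariance of $\mu$,
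\[ -\int_{\wt X}\Lambda\,dd^c\Lambda\leq CN\mu(\{\Lambda>0\})\leq CN^2e^{-cN}|\cG| . \]
Dividing by the degree $|\cG|/M_X$ of $\wt X\to X$ gives $\langle\hat\Lambda,\hat\Lambda\rangle\leq CN^2e^{-cN}M_X$ on $X$.

\emph{Step 4.}
We have $\langle\hat A_X,\hat\Lambda\rangle=-\hat A_X\cdot\hat\Lambda$. By Cauchy--Schwarz and \eqref{AA},
\[ \hat A_X\cdot\hat\Lambda\leq n^{O(1)}\,\fh^{1/2}e^{-cN/2}\,(D_X+M_X). \]
By \eqref{MX} and the choice of $j$, we have $\sum_X(D_X+M_X)\leq2d^{n-j}$. Summing over $X$ and comparing with \eqref{big} gives $\fh\geq n^{-O(1)}e^{cN}$. Since $N\asymp n$, the proposition follows.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{upper}
We have $\fh\leq n^{C}$.
\end{prop}

\begin{proof}
This time let $j$ be the least integer with $2^{\rho d^j/2}\geq d^{2n}$. Again $d^j\asymp n$. By \eqref{MX} we have $M_X\geq d^{2n}\geq D_X$.

Call the points of $X$ over $t=\infty$ \emph{cusps}. Enlarging $k$ once and for all, we may choose $b\in k$ and $e\geq1$ such that $f$ is monic in the coordinate $bx$, and $Y$ splits over $k(((bx)^{-1/e}))$. Put $e_j=ed^j$. Each solution of $f^j(x)=t$, together with the $e$-th roots of $bx$, lies in
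\[ k(\mu_{e_j})(((bt)^{-1/e_j})) . \]
So $W_j$ splits over this field. Consequently each cusp $z$ has degree $O(n)$ over $k$ and ramification index $e_z=O(n)$.

Apply Eisenstein's theorem to the $O(n)$ expansions of $x$ and $y$ at $t=\infty$. We get numbers $R_u\geq1$, depending only on the place of $k$ under $u$ and almost all equal to $1$, with $\sum_un_u\log R_u\leq n^{O(1)}$ and the following property. The part of $X$ where $|t|_u>R_u$ is a disjoint union of discs $\mathcal N_{z,u}$, one about each cusp $z$.

Let $\hat z$ be the adelic divisor with underlying divisor $e_zz$ whose Green function is $\log(|t|_u/R_u)$ on $\mathcal N_{z,u}$ and $0$ elsewhere. As before, its Green functions and curvature are nonnegative. Adding the principal divisor of $t$ where necessary, \eqref{pairing} gives
\[ \hat z\cdot\hat z'\geq0\quad(z\neq z'),\qquad\hat z\cdot\hat L=0,\qquad\hat z^2=-e_z\sum_un_u\log R_u . \]

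Let $w$ be the place in \eqref{AI}. For every $u\mid w$ and every $\gamma\in f^{-(n-j)}(\alpha)$,
\[ \log^+|\gamma|_u\geq d^{j-n}\log^+|\alpha|_w-C\geq\fh/I-C . \]
We may assume that $\fh$ exceeds a large power of $n$, since otherwise we are done. Then $\log(|\gamma|_u/R_u)\geq\fh/(2I)$.

Fix one place $u_0\mid w$. Each $a\in A$ lies in $\mathcal N_{z,u_0}$ for one cusp $z$. Let $Z$ be the set of all conjugates over $k(\alpha)$ of these cusps. Since $A$ is Galois stable, for \emph{every} $u\mid w$ each $a\in A$ lies in $\mathcal N_{z,u}$ for some $z\in Z$. Put $\hat Z_X=\sum_{z\in Z\cap X}\hat z$, and let $m_X$ be its degree. The bounds on the cusps give
\begin{equation}\label{few}
\sum_Xm_X\leq n^{O(1)}|A| .
\end{equation}

By \eqref{pairing} we have $\hat A_X\cdot\hat Z_X\geq cD_X\fh$. On the other hand,
\[ \frac{m_X}{M_X}\,\hat A_X\cdot\hat L\leq n^{O(1)}d^{-n}D_X\fh . \]
Hence $|\langle\hat A_X,\hat Z_X\rangle|\geq cD_X\fh/2$. We also have $\langle\hat Z_X,\hat Z_X\rangle\leq n^{O(1)}m_X$, and \eqref{AA} gives $\langle\hat A_X,\hat A_X\rangle\leq n^{O(1)}D_X\fh$. By Cauchy--Schwarz,
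\[ D_X\fh\leq n^{O(1)}m_X . \]
Summing over $X$ and using \eqref{few} yields $\fh\leq n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hilbert}]
Propositions~\ref{lower} and~\ref{upper} contradict each other for large $n$.
\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and \ref{uniform}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Suppose there are triples $(H,M,\alpha)$ as in the statement with $[H:M]$ arbitrarily large. If $H\cap\Gamma\subseteq M$, then
\[ [H:M]=[H\Gamma:M\Gamma]\leq[G_\infty:G_{\alpha,\infty}\Gamma]\leq[k(\alpha):k]\leq I . \]
So Proposition~\ref{reduce} applies once $[H:M]>I_1$. In particular $f$ is not special, and we obtain pairs $(n,Y)$ with $n$ arbitrarily large and $|Y|\leq II_1$.

There are only finitely many transitive $G_\infty$-sets of this size. So one $Y$ occurs with infinitely many $n$. Since the groups $R_n$ decrease, this $Y$ is free. For each of these $n$ there is $\alpha\in\cA_I$ such that at least $d^n/I$ points of $f^{-n}(\alpha)$ lift to $Y$. This contradicts Theorem~\ref{hilbert}, applied with a rational $\rho<1/I$.
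\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Take $I'$ from Theorem~\ref{uniform}. Choose $m$ so that $\St(m)$ lies in each of the finitely many open subgroups of $G_\infty$ of index at most $II'$. Let $\alpha\in\cA_I$ satisfy $[G_m:G_{\alpha,m}]\leq I$, and put $H=G_{\alpha,\infty}\St(m)$. Then $[G_\infty:H]=[G_m:G_{\alpha,m}]$.

If $G_{\alpha,\infty}\neq H$, then $G_{\alpha,\infty}$ lies in a maximal open subgroup $M$ of $H$. By Theorem~\ref{uniform}, $[G_\infty:M]\leq II'$, so $\St(m)\subseteq M$. But then $H\subseteq M$, which is absurd. Hence $G_{\alpha,\infty}=H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Every algebraic integer in $U(k)$ belongs to $\cA_1$, so the first assertion is the case $I=1$ of Theorem~\ref{main2}. The second follows from Hilbert's irreducibility theorem for the finite extension $K_m/k(t)$.
\end{proof}

\section{Further questions}\label{further}

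The second condition in \eqref{AI} enters only in Proposition~\ref{upper}. Without it, Proposition~\ref{lower} still shows that a base point violating Theorem~\ref{hilbert} at level $n$ has height at least $d^{(1+c)n}$. What we cannot exclude is a point of very large height whose denominator has many prime factors. This resembles the open case of Serre's uniformity problem, where Runge's method does not apply.

\begin{question}
Does Theorem~\ref{main1} hold for all $\alpha\in U(k)$?
\end{question}

For a PCF rational function, the analog of $W_j$ has cusps over the post-critical points, but their fields of definition can be very large. Then \eqref{few} fails, so a different upper bound would be needed.

Finally, the proof of Lemma~\ref{trigger} is by compactness. An explicit version of that lemma would be the main step toward an explicit value of $m$ in Theorem~\ref{main1}.

\end{document}
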